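# Open-flow mixing: Existence, onset and breakdown of strange eigenmodes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the decay of a blob of dye in an infinite channel with a time-periodic stirring region whose chaotic saddle is a hyperbolic horseshoe. We prove that the solution of the advection-diffusion equation converges to a strange eigenmode, with a spectral gap that stays open as the diffusivity $\kappa$ vanishes. A single formula gives the moments of the concentration throughout the transient. The moment of order $q$ joins the eigenmode at time $|\log\kappa|/2\lambda_q+O(|\log\kappa|^{1/2})$, where $\lambda_q$ is a Lyapunov exponent that decreases with $q$. No-slip walls limit this picture even when they are far from the saddle: the ultimate decay rate tends to the smaller of the escape rate and $0.3958$ times the wall shear rate. Flows with a separation point on a wall, where experiments found no eigenmode, do possess one, but its decay rate vanishes with $\kappa$.

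## I. Introduction

Continuous mixers for glass, food or pulp push a viscous fluid through a short stirred section. An impurity entering this section is stretched into filaments, blurred by diffusion and gradually washed out. We ask what pattern it leaves, how soon the pattern forms, and how fast it fades.

In closed vessels, periodic stirring produces patterns that recur with decreasing contrast [2,3]. These *strange eigenmodes* are Floquet modes of the advection-diffusion equation [4]. For uniformly hyperbolic closed systems, the leading spectrum converges as the noise vanishes [5,6]. No-slip walls are known to slow the decay [7].

In open flows, transport is organized by the *chaotic saddle*, the set of orbits that never leave the mixer [8]. Gouillart, Dauchot, Thiffeault and Roux [1] gave experimental evidence of an eigenmode for their "butterfly" protocol, in which the rods help the fluid along the walls. They explained it by a nonrigorous argument for a one-dimensional baker's map. They found no eigenmode for the "breaststroke" protocol, which has separation points on the walls. A sequel [9] obtained a power law for the variance of the pattern by a blurring argument, and noted the difficulty of assigning a single time to the start of diffusion. Klünker et al. [10] computed such patterns with finite Markov chains.

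The closest rigorous results concern dynamics killed on leaving a bounded region. Kifer [11] proved that the principal eigenvalue of a weak diffusion near a hyperbolic set tends to a topological pressure. Bassols-Cornudella, Castro and Lamb [12] proved stability of the conditioned invariant measures under small noise. These results concern eigenvalues and weak limits. They do not resolve the concentration at the diffusive scale, which is what its moments measure.

Here we treat the full equation in the infinite channel. We prove the eigenmode scenario of Ref. [1], and the power law of Ref. [9] for every moment. We also obtain three results that are, to our knowledge, new even as predictions: a law for the moments during the transient, a sharp onset time for each moment, and a sharp threshold beyond which the walls override the saddle.

Sections II and III describe the flow and its saddle, and Section IV states the main theorem. We reduce the problem to a noisy horseshoe in Section V and solve it by symbolic dynamics in Section VI. Section VII deals with deviations caused by the walls.

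## II. Set-up and methods

The channel is $\Omega=\mathbb R\times(0,1)$, with points $z=(x,y)$. The velocity $v$ is smooth up to the walls, $1$-periodic in time, divergence-free and tangent to the walls. For $|x|\ge\ell$ it equals $(U(y),0)$, with $U>0$ in $(0,1)$. The stirrers enter only through $v$. The concentration obeys

$$\partial_tC+v\cdot\nabla C=\kappa\Delta C,\qquad \partial_yC=0\text{ on the walls},\qquad C(\cdot,0)=f_0.\tag{1}$$

We write $P$ for the propagator over one period, $w=\sqrt\kappa$ for the Batchelor scale, and $L=\log(1/w)$.

Throughout, $\kappa$ is small. Constants, including those implied by $\lesssim$ and $\asymp$, are independent of $\kappa$ and of time. The constant $\theta<1$ may increase from line to line. By $n=O(L)$ we mean $n\le ML$ for an arbitrary fixed $M$, on which implied constants may depend.

Our first assumption expresses the butterfly geometry.

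**(A1)** Either $v_1>0$ on the walls, and we set $\gamma_{\rm w}=\infty$; or $v=0$ on the walls and the inward derivative of $v_1$ there is always at least $g=\min(U'(0),-U'(1))>0$. In the second case we set

$$\gamma_{\rm w}=2(c_0/3)^{3/2}g\simeq0.3958\,g,\tag{2}$$

where $-c_0\simeq-1.0188$ is the largest zero of $\mathrm{Ai}'$.

In both cases there is $y_0>0$ such that $v_1>0$ and $|v_2|\lesssim d\,v_1$ at distance $0<d\le y_0$ from a wall. So $\log d$ changes by a bounded amount during a passage through this layer, and the orbit of a compact subset of $\Omega$ stays away from the walls. We call $K_0=[-\ell,\ell]\times[y_0,1-y_0]$ the core.

We use the representation $P^nf(z)=\mathbb Ef(Y_n)$, where

$$dY=-v(Y,-t)\,dt+\sqrt{2\kappa}\,d\mathbf B,\qquad Y_0=z,$$

with reflection at the walls. Let $\omega_k$ be the noise increment during period $k$, and $\|\omega_k\|$ its supremum. During that period the path stays within $O(\|\omega_k\|)$ of a noiseless one. A step is *good* if $\|\omega_k\|\le\delta=\kappa^{1/8}$. A bad step has probability $O(\exp(-c\kappa^{-3/4}))$.

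Let $S$ be the inverse of the period map of $v$. Extend $v$ to a divergence-free field on $\mathbb R^2$ with bounded derivatives. Without reflection, one step is then an area-preserving diffeomorphism $S_\omega$, within $O(\|\omega\|)$ of $S$ in every $C^j$ norm. Put $\hat Pf=\mathbb E\,f\circ S_\omega$, and let $G$ be the same average conditioned on a good step. Both $\hat P$ and its adjoint satisfy

$$\|\nabla^j\hat Pf\|_q\lesssim w^{-j}\|f\|_q,\qquad j\le2,\quad 1\le q\le\infty.\tag{3}$$

Indeed, the Bismut formula [13] gives $\nabla\hat Pf=(2\kappa)^{-1/2}\,\mathbb E[f(Y_1)\int_0^1DY_t^{\mathsf T}d\mathbf B]$. Integration by parts bounds the integral and its gradient by $O(\sup|\mathbf B|)$, uniformly in $z$. Area preservation then gives $j=1$. For $j=2$, differentiate the formula over half a period and use $j=1$ over the other half.

## III. Filament widths and the chaotic saddle

The saddle $\Lambda$ is the set of points of $\Omega$ whose orbit is bounded in both time directions. We assume that it is a mixing horseshoe, presented in the usual way [14].

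**(A2)** There are finitely many disjoint closed rectangles $R_i\subset\Omega$, at least two, with smooth coordinates $(a,b)\in I_i\times I_i'$. The saddle is the set of points whose orbit stays in the interior of $R=\bigcup R_i$. The transition $i\to j$ is allowed if $S(R_i)$ meets $R_j$. In that case $S$ sends $(a,b)\in R_i$ to $(a',b')\in R_j$ exactly when

$$a=A(a',b),\qquad b'=B(a',b).\tag{4}$$

Here $(A,B)$ is a smooth map of $I_j\times I_i'$ into the interior of $I_i\times I_j'$, and a contraction for the maximum norm. Some power of the transition matrix is positive.

An allowed word $\mathbf i=(i_0,\dots,i_m)$ of depth $m$ defines the strip $R_{\mathbf i}=\bigcap_jS^{-j}R_{i_j}$. This is the filament of fluid that has visited these rectangles during the last $m$ periods. Its area $|\mathbf i|$ is comparable to its width, and adding a letter changes $|\mathbf i|$ by a bounded factor.

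We use the following standard facts [15]. The pressure

$$p(s)=\lim_{m\to\infty}\frac1m\log\sum_{\text{depth }m}|\mathbf i|^s$$

is analytic, convex and strictly decreasing to $-\infty$. The escape rate is $\gamma=-p(1)>0$, and we put $r=e^{-\gamma}$. There are probability measures $\mu_s$ on infinite words with

$$\mu_s(\mathbf i)\asymp|\mathbf i|^se^{-mp(s)},\tag{5}$$

locally uniformly in $s$. The Lyapunov exponent of $\mu_s$ is $\lambda(s)=-p'(s)$. It is strictly decreasing unless all periodic orbits of $\Lambda$ have the same exponent.

For an infinite word, let $m_w$ be the first depth at which $|\mathbf i|\le w$. Then $m_w\lesssim L$, and

$$\mu_s\bigl(|m_w-L/\lambda(s)|>u\sqrt L\bigr)\lesssim e^{-cu},\qquad u\ge0.\tag{6}$$

To see this, note that at depth $j\lesssim L$, Eq. (5) gives $\int|\mathbf i|^td\mu_s\lesssim e^{-jt\lambda(s)+O(jt^2)}$. Now apply Markov's inequality with $t=\pm L^{-1/2}$.

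Finally, for $q\ge1$ we define

$$p(s_q)=-q\gamma,\qquad \lambda_q=\lambda(s_q),\qquad t_q=L/\lambda_q.$$

In particular $s_1=1$.

## IV. Butterfly flows: onset of the strange eigenmode

The blob $f_0$ is Lipschitz, has compact support in $\Omega$, satisfies $0\le f_0\le1$, and is positive at some point of the stable manifold of $\Lambda$. We observe it in a bounded open set $D\supset R$ with $\bar D\subset\Omega$.

**Theorem 1.** *Assume (A1), (A2) and $\gamma<\gamma_{\rm w}$, and fix $q\ge1$.*

*(a) The propagator $P$ has a positive eigenfunction $\varphi$, independent of the blob, with eigenvalue $r_\kappa=e^{-\gamma}(1+O(w))$. Normalize it by $\int_D\varphi=1$. There is an amplitude $C_\infty\asymp1$ such that, for all $n\ge0$,*

$$\sup_D|C(\cdot,n)-C_\infty r_\kappa^n\varphi|\le\kappa^{-c}(\theta r_\kappa)^n.\tag{7}$$

*(b) The eigenmode satisfies $\int_D\varphi^q\asymp w^{1-s_q}$.*

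*(c) There is a constant $n_*$ such that, for $n_*\le n=O(L)$,*

$$\int_DC(z,n)^q\,dz=e^{O(\sqrt L)}\min_{1\le s\le s_q}w^{1-s}e^{np(s)}.\tag{8}$$

*(d) Let $E_q(n)$ be the $L^q(D)$ norm of $C(\cdot,n)-C_\infty r_\kappa^n\varphi$ divided by that of $C_\infty r_\kappa^n\varphi$. There is a constant $u_0$ such that*

$$E_q(n)\gtrsim1\quad\text{for }n\le t_q-u_0\sqrt L,$$

$$E_q(n)\lesssim e^{-cu}+\kappa\quad\text{for }n\ge t_q+u\sqrt L,\ u\ge1.$$

Equation (8) describes three stages.

1. Before $t_1$ the minimum is at $s=1$. Most of the dye is undiluted, and every integral $\int C^q$ decays at rate $\gamma$.
2. Between $t_1$ and $t_q$ the minimizer solves $\lambda(s)=L/n$. The decay rate $-p(s)$ drifts from $\gamma$ to $q\gamma$.
3. After $t_q$ the moment follows the eigenmode.

Unless all periodic orbits stretch equally, $t_q$ increases strictly with $q$. High moments are carried by weakly stretched filaments, which are the last to reach the Batchelor scale. For $q=2$, part (b) is the law proposed in Ref. [9], with correlation dimension $3-s_2$.

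As an illustration, take the baker's map of Ref. [1], which is discontinuous and so not covered by the theorem. There $e^{p(s)}$ is the larger root of $\zeta^2=0.6^s\zeta+0.24^s$. Our formulas give $t_1\simeq1.65L$ and $t_q\to1.96L$ as $q\to\infty$. The mean stretching rate of the closed map, used in Ref. [1], would give the single time $1.49L$.

## V. Reduction to a noisy horseshoe

In this section $0<\gamma'<\gamma_{\rm w}$ is arbitrary. We first control the walls and the ends of the channel with an exponential weight. Such weights are familiar from the large-deviation theory of shear dispersion [16].

**Lemma 1.** *There are a constant $\beta>0$, a compact set $K_*\subset\Omega$, and a weight $W=e^{\alpha x}\Theta(y)$ with $\alpha=\beta/w$ and $1\le\Theta\lesssim1$, such that $PW\le e^{-\gamma'}W$ outside $K_*$.*

*Proof.* Fix $\gamma''\in(\gamma',\gamma_{\rm w})$. The generator $\mathcal A=-v\cdot\nabla+\kappa\Delta$ gives

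$$\mathcal AW/W=-\alpha v_1+\beta^2+(\kappa\Theta''-v_2\Theta')/\Theta.$$

We arrange that this is at most $-\gamma''$ outside $K_0$. For slipping walls, take $\beta=\Theta=1$.

For no-slip walls, choose $g'<g$ such that $\beta^2=(c_0/3)^{3/2}g'$ satisfies $2\beta^2>\gamma''$. Decrease $y_0$ so that $v_1\ge g'd$ in the wall layers. With $\eta=d/w$, let

$$\Psi(\eta)=\mathrm{Ai}\bigl((\beta g')^{1/3}\eta-c_0\bigr).$$

This function is positive, $\Psi'(0)=0$, and $\Psi''=(\beta g'\eta-3\beta^2)\Psi$. For $\Psi_\epsilon=\Psi+\epsilon$ we get

$$\Psi_\epsilon''+(\beta^2+\gamma''-\beta g'\eta)\Psi_\epsilon=-(2\beta^2-\gamma'')\Psi+\epsilon(\beta^2+\gamma''-\beta g'\eta).$$

For small $\epsilon$, the right side is below a negative constant on $[0,\infty)$. This remains true if $\Psi$ is cut off at a large fixed $\eta$, since $\Psi$ and $\Psi'$ decay rapidly. Let $\Theta$ be the resulting function divided by $\epsilon$. The term $v_2\Theta'$ is $O(w)$, because $v_2=O(d^2)$. Outside the wall layers and the core, $\alpha v_1\gtrsim\alpha$ dominates. The required inequality follows, and $\mathcal AW\lesssim\alpha W$ everywhere.

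Let $K_*$ be the set of points whose noiseless backward path comes within $y_0/2$ of $K_0$ during one period. Paths avoiding $K_0$ contribute at most $e^{-\gamma''}W$ to $PW$. From $z\notin K_*$, the probability of hitting $K_0$ is $O(e^{-c(1+x^2)/\kappa})$. Such paths contribute at most $e^{O(\alpha)}$ times this probability, which is $o(W(z))$ uniformly. ∎

Choose a compact set $K\subset\Omega$ containing $K_*$, $\bar D$ and the blob. Choose $c_1$ with $K\subset\{|x|<c_1\}$, and put $X=c_1+2$. For a small fixed $\delta_0$, let $\mathcal T$ be the set of points reached from $K$ by $\delta_0$-pseudo-orbits of $S$ lying in $\{x>-X\}$.

The closure of $\mathcal T$ is compact in $\Omega$. Indeed, noiseless backward paths from $K$ stay away from the walls, and move upstream at a speed bounded below while outside $K_0$. After its last visit to $K$, a pseudo-orbit therefore shadows such a path and crosses $x=-X$ within a bounded number of steps. It cannot then come back in $O(L)$ good steps, since its height changes by only $O(L\delta)\to0$.

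Define, with essential suprema,

$$|f|_{\mathcal T}=\sup_{\mathcal T}|f|,\qquad |f|_W=e^{-(c_1+1)\alpha}\sup_\Omega\frac{|f|}W,\qquad\|f\|=\max(|f|_{\mathcal T},|f|_W).$$

A good step from $\mathcal T$ avoids the walls. It ends either in $\mathcal T$ or in $\{x\le-X\}$, where $|f|\lesssim e^{-\alpha}\|f\|$. Bad steps contribute $e^{O(\alpha)-c\kappa^{-3/4}}\|f\|$, which is smaller still. Thus $Pf=G(1_{\mathcal T}f)+O(e^{-\alpha})\|f\|$ on $\mathcal T$.

Lemma 1 outside $K$, and $W\ge e^{-c_1\alpha}$ on $K$, give

$$|Pf|_W\le\max(e^{-\gamma'}|f|_W,\ e^{-\alpha}|Pf|_{\mathcal T}).$$

Hence $\|P\|\le1+O(e^{-\alpha})$. Iterating, we obtain for $n=O(L)$

$$P^nf=G^n(1_{\mathcal T}f)+O(e^{-\alpha/2})\|f\|\quad\text{on }\mathcal T,\tag{9}$$

$$|P^nf|_W\lesssim e^{-\gamma'n}\|f\|.\tag{10}$$

We next pass to the rectangles. Let $0\le\chi\le1$ be smooth, compactly supported in $\Omega$, and equal to $1$ near the closure of $\mathcal T\cup S\mathcal T\cup S^{-1}\mathcal T$. Consider good paths of length $O(L)$ with both ends in the support of $\chi$. The argument above, with larger $K$ and $X$, confines them to a fixed compact subset of $\Omega$.

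There is then a constant $n_0$ such that these paths lie in $R$ apart from their first and last $n_0$ points. Otherwise a limit with $\kappa\to0$ and $n_0\to\infty$ would produce a bounded orbit through a point outside the interior of $R$.

In (9), replace the first and last factors $G$ by $\hat P$, at the cost of a bad-step probability. Write $G_R=1_RG1_R$ and $k=n-2n_0-2\ge0$. For any test function $\zeta$ supported in $\mathcal T$,

$$\int\zeta\,P^nf=\int_Rh\,G_R^kF+O(e^{-\alpha/2})\|\zeta\|_1\|f\|,\tag{11}$$

where

$$h=(G^*)^{n_0}(\chi\hat P^*\zeta),\qquad F=G^{n_0}\bigl(\chi\hat P(1_{\mathcal T}f)\bigr).$$

By (3), the function $H=|h|+w|\nabla h|+w^2|\nabla^2h|$ obeys $\|H\|_{q'}\lesssim\|\zeta\|_{q'}$ for $1\le q'\le\infty$. Also $\|F\|_{\rm Lip}\lesssim w^{-1}\|f\|$, where the Lipschitz norm includes the supremum.

For the blob $f=f_0$ we write $F_0$. Then $F_0\ge0$ and $\|F_0\|_{\rm Lip}\lesssim1$. Taking $n_0$ large, we also have $F_0\gtrsim1$ on a fixed disc around a point $z_0$ with $S^{-j}z_0\in R$ for all $j\ge0$.

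## VI. Symbolic dynamics of the noisy horseshoe

### A. Evolution of curves

We follow densities carried by curves, a standard device of hyperbolic dynamics [17].

For good noise, $S_\omega$ has the form (4), with the same transitions and with $A,B$ changed by $O(\|\omega\|)$ in $C^3$. Given a word of depth $m$ and good noises, contraction gives a unique orbit $(a_k,b_k)$ for each pair $(b_0,a_m)$.

Compare two orbits with the same word. Put $\epsilon_k=0$ if their noises coincide, and $\epsilon_k=\|\omega_k\|$ if the second is noiseless. Let $\Delta_k$ be the larger of their differences in $a_{k-1}$ and $b_k$. Let $\Delta_0$ and $\Delta_{m+1}$ be their differences in $b_0$ and $a_m$. Then $\Delta_k\le\theta\max(\Delta_{k-1},\Delta_{k+1})+O(\epsilon_k)$, so

$$\Delta_k\lesssim\theta^k\Delta_0+\theta^{m-k}\Delta_{m+1}+\sum_j\theta^{|k-j|}\epsilon_j.\tag{12}$$

Along a curve of slope $\sigma=db/da$,

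$$\frac{da_{k-1}}{da_k}=\frac{A_{a'}}{1-A_b\sigma_{k-1}},\qquad\sigma_k=B_{a'}+B_b\,\sigma_{k-1}\frac{da_{k-1}}{da_k}.\tag{13}$$

The first quantity has modulus between a positive constant and $\theta$. The Möbius map $\sigma_{k-1}\mapsto\sigma_k$ sends $[-1,1]$ into $[-\theta,\theta]$, so it uniformly contracts the coordinate $\operatorname{artanh}\sigma$. Differences of slopes therefore obey (12) as well, with the initial difference of slopes included in $\Delta_0$. Summing logarithms in (13) gives

$$|da_0/da_m|\asymp|\mathbf i|\exp O\Bigl(\sum_k\|\omega_k\|\Bigr).\tag{14}$$

A *standard curve* $\Gamma$ is a graph over some $I_i$, of slope at most $\theta$, together with a probability density $\nu(a)$. We require $\operatorname{artanh}\sigma$ and $\log\nu$ to be Lipschitz with two large fixed constants. Write $\langle F\rangle_\Gamma$ for the average of $F$ on $\Gamma$.

The image of $\Gamma$ under $S_\omega$ has one piece $\Gamma_{j\omega}$ in each allowed rectangle, of mass $\mathfrak m_{j\omega}(\Gamma)\gtrsim1$. After normalization these pieces are standard, since by (13) each Lipschitz constant is multiplied by at most $\theta$ and increased by $O(1)$.

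**Lemma 2.** *There are a number $\rho=r(1+O(w))$, a function $\pi\asymp1$ on standard curves, and a positive linear functional $\psi$ with $\psi(1)=1$, such that for all $k\ge0$*

$$\langle G_R^kF\rangle_\Gamma=\rho^k\bigl[\psi(F)\pi(\Gamma)+O(\theta^k\|F\|_{\rm Lip})\bigr].\tag{15}$$

*Moreover, $\langle G_R^kF_0\rangle_\Gamma\asymp\rho^k$ for $k$ at least some constant $k_1$.*

*Proof.* On functions of curves, $G_R$ acts as

$$\mathcal L\Phi(\Gamma)=\mathbb E\sum_j\mathfrak m_{j\omega}(\Gamma)\Phi(\Gamma_{j\omega}).$$

From now on, expectations are conditioned on good steps. Call two curves $m$-close if they descend from two curves in one rectangle by the same $m$ transitions and noises. Their positions and slopes differ by $O(\theta^m)$.

Their log-densities also differ by $O(\theta^m)$, for a larger $\theta$. Indeed, take the difference of $\log|da_{k-1}/da_k|$ between the two curves. It is $O(\theta^k)$, and it varies by $O(\theta^{m-k})$ with $a_m$. The initial densities contribute a variation $O(\theta^m)$. The sum of these variations is $O(\theta^{m/2})$, and normalization removes the constant part.

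Thus, on $m$-close pairs, $\log\mathfrak m_{j\omega}$ differs by $O(\theta^m)$ and $\langle F\rangle_\Gamma$ by $O(\theta^m\|F\|_{\rm Lip})$.

Let $\mathcal K(c_*)$ be the cone of functions $\Phi\ge0$ with $\Phi(\Gamma)\le e^{c_*\theta^m}\Phi(\tilde\Gamma)$ for all $m$-close pairs and all $m\ge0$. Then $\mathcal L$ maps $\mathcal K(c_*)$ into $\mathcal K(\theta c_*+O(1))$. For large $c_*$ this lies in $\mathcal K(\theta'c_*)$ with $\theta'<1$.

Since a power of the transition matrix is positive, a fixed power of $\mathcal L$ sends $\Phi$ to a function $\Phi'$ with $\inf\Phi'\gtrsim\sup\Phi'$. Both $\Phi'-(1-\theta')\inf\Phi'$ and $2\sup\Phi'-\Phi'$ lie in $\mathcal K(c_*)$. So the image has bounded diameter $\Delta$ in the Hilbert metric of the cone.

By Birkhoff's theorem [18], that power contracts this metric by the factor $\tanh(\Delta/4)<1$. This gives exponential convergence to a leading eigenfunction $\pi$, with constants independent of $\kappa$. Adding a large multiple of $\|F\|_{\rm Lip}$ puts $\langle F\rangle_\Gamma$ in the cone, which proves (15).

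For $F=1$, use (14) and $\mathbb Ee^{\pm c\|\omega\|}=1+O(w)$. This yields $\rho=r(1+O(w))$.

Finally, every curve has a descendant of fixed depth $k_1$ whose last $j$ transitions follow $S^{-j}z_0,\dots,z_0$. By (12) it passes within $O(\theta^j+\delta)$ of $z_0$. For large fixed $j$, this gives $\langle G_R^{k_1}F_0\rangle_\Gamma\gtrsim1$ for all $\Gamma$. Apply $\mathcal L^{k-k_1}$ to conclude. ∎

Note that $\rho^k\asymp r^k$ for $k=O(L)$. For depths $m=O(L)$, the noisy strip $R^\omega_{\mathbf i}$ has width comparable to $|\mathbf i|$, by (14) and $m\delta\to0$. For $k\ge m$ define

$$\mathcal C_{\mathbf i}(k)=\mathbb E\int_{R_{\mathbf i}^\omega}h\,(G_R^{k-m}F)\circ S_{\omega_m}\circ\dots\circ S_{\omega_1},\qquad H_{\mathbf i}=\mathbb E\int_{R^\omega_{\mathbf i}}H.$$

If a family of words of depth at most $k$ partitions the infinite words, its $\mathcal C_{\mathbf i}(k)$ sum to $\int_Rh\,G_R^kF$.

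Slice the strip along lines $b=\text{const}$, and let $\tilde h$ be $h$ times the area factor of the chart. Each slice is mapped onto a full graph, which carries the signed density $\tilde h\,|da_0/da_m|$. Adding and subtracting a large constant to $\tilde h$ writes this as a difference of multiples of standard densities. Their total mass is at most a constant times

$$|\mathbf i|\bigl(\sup|\tilde h|+|\mathbf i|\sup|\partial_a\tilde h|\bigr)\lesssim\int_{\rm slice}\bigl(|\tilde h|+|\mathbf i||\partial_a\tilde h|+|\mathbf i|^2|\partial_a^2\tilde h|\bigr),$$

by the one-dimensional Sobolev inequality. For $|\mathbf i|\le w$, Lemma 2 therefore gives

$$\mathcal C_{\mathbf i}(k)=\rho^{k-m}\bigl[\psi(F)\pi_{\mathbf i}(h)+O(\theta^{k-m}\|F\|_{\rm Lip}H_{\mathbf i})\bigr],\qquad|\pi_{\mathbf i}(h)|\lesssim H_{\mathbf i},\tag{16}$$

with $\pi_{\mathbf i}$ linear. For words of depth zero, the same holds with $w^{-2}H_{\mathbf i}$ in place of $H_{\mathbf i}$.

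### B. The eigenmode

Sum (16) over words of depth zero, insert the result in (11), and use the duality of $L^1$ and $L^\infty$. We obtain a function $\tilde\varphi$ on $\mathcal T$ with $0\le\tilde\varphi\lesssim\kappa^{-1}$ such that, for $n=O(L)$,

$$|\rho^{-n}P^nf-\tilde\psi(f)\tilde\varphi|_{\mathcal T}\lesssim\theta^nw^{-3}\|f\|.\tag{17}$$

Here $\tilde\psi(f)=\psi(F)$ satisfies $|\tilde\psi(f)|\lesssim\|f\|$ and $\tilde\psi(f_0)\asymp1$. Keeping only paths that stay in $R$, we also have

$$C(\cdot,n)\ge G_R^{n-n_0-1}F_0-O(e^{-\alpha/2})\quad\text{on }R.\tag{18}$$

With Lemma 2 and (17), this shows that $\int_R\tilde\varphi\gtrsim1$.

Now take $\gamma<\gamma'<\gamma_{\rm w}$, and increase $\theta$ so that $e^{-\gamma'}\le\theta\rho$. Given $J\ge8$, choose $N\asymp L$ with $\theta^Nw^{-3}\le\kappa^J$. Put $Q=\rho^{-N}P^N$ and $\hat\varphi=Qf_0/\tilde\psi(f_0)$. By (10) and (17),

$$\|Qf-\tilde\psi(f)\hat\varphi\|\lesssim\kappa^J\|f\|.$$

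Compare $Q(Qf_0)$ with (17) at time $2N$. This gives $\tilde\psi(\hat\varphi)=1+O(\kappa^{J-1})$. Thus $Q=\Pi+O(\kappa^{J-2})$, where $\Pi=\tilde\psi(\cdot)\hat\varphi/\tilde\psi(\hat\varphi)$ is a rank-one projection of norm $O(\kappa^{-1})$.

Outside the discs of radius $\kappa^{J/2}$ around $0$ and $1$, the resolvent of $\Pi$ is $O(\kappa^{-1-J/2})$. A Neumann series gives the same bound for $Q$. Hence $Q$ has one simple eigenvalue in the disc around $1$. Contour integration shows that its projection $\Pi_\kappa$ satisfies

$$\Pi_\kappa=\Pi+O(\kappa^{J-4}),\qquad\|Q^j(1-\Pi_\kappa)\|\lesssim\kappa^{jJ/2-1}.$$

The propagator $P$ commutes with $Q$, so it acts on the range of $\Pi_\kappa$ as a number $r_\kappa$. The function $\Pi_\kappa f_0=:C_\infty\varphi$ is a nonzero limit of positive functions. Therefore $r_\kappa>0$, and $\varphi>0$ by the maximum principle. The function space does not depend on the blob, so neither does $\varphi$.

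Take $J=8$, and use $N\asymp L$ and $\|P^j\|\le2$ for $j\le N$. This proves (7).

The quantities $r_\kappa,\Pi_\kappa,\rho,\tilde\varphi$ do not depend on $J$. So $r_\kappa-\rho$ and $|C_\infty\varphi-\tilde\psi(f_0)\tilde\varphi|_{\mathcal T}$ are smaller than any power of $\kappa$. This proves (a), except for the bound on $C_\infty$, which is obtained next.

### C. Moments

Let $\mathcal I$ be the family of words stopped at depth $m_w$, and $\mathcal I_k$ the family stopped at depth $\min(m_w,k)$. All these words have $|\mathbf i|\gtrsim w$. We claim that for $n_*\le n=O(L)$,

$$\int_DC(z,n)^q\,dz\asymp Z(n):=\sum_{\mathbf i\in\mathcal I_n}|\mathbf i|\,r^{q(n-m)}.\tag{19}$$

Since $Z(n+1)\asymp Z(n)$, bounded shifts in time do not matter.

For a fixed noise, the strips of either family are disjoint. Hölder's inequality, with $1/q+1/q'=1$, then gives for any weights $c_{\mathbf i}\ge0$

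$$\sum c_{\mathbf i}H_{\mathbf i}\lesssim\|\zeta\|_{q'}\Bigl(\sum|\mathbf i|c_{\mathbf i}^q\Bigr)^{1/q}.\tag{20}$$

For the blob, $|\mathcal C_{\mathbf i}(k)|\lesssim r^{k-m}H_{\mathbf i}$ on $\mathcal I_k$. This follows from (16) if $m<k$, and is immediate if $m=k$. Equations (11) and (20) give the upper bound in (19).

For the lower bound, widen $R_{\mathbf i}$ inside its rectangle by a large fixed multiple of $w$ in the $a$ direction. Call the result $\hat R_{\mathbf i}$. These sets have areas comparable to $|\mathbf i|$, and bounded overlap within each family.

By (12), noise displaces a strip by $O(\sum_j\theta^j\|\omega_j\|)$, which has mean $O(w)$. So $R_{\mathbf i}^\omega\subset\hat R_{\mathbf i}$ with probability at least $1/2$. Equation (18) and Lemma 2 now give

$$\int_{\hat R_{\mathbf i}}C(z,n)\,dz\gtrsim|\mathbf i|\,r^{n-m}\qquad\text{if }m\le n-n_0-1-k_1.\tag{21}$$

Apply Jensen's inequality on each $\hat R_{\mathbf i}$ and sum over $\mathcal I_{n-n_0-1-k_1}$. This proves (19).

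To evaluate $Z$, use (5) and $r^q=e^{p(s_q)}$. For any $s\in[1,s_q]$,

$$Z(n)\asymp w^{1-s}e^{np(s)}\int\Bigl(\frac w{|\mathbf i|}\Bigr)^{s-1}e^{-(n-m)(p(s)-p(s_q))}\,d\mu_s,\tag{22}$$

where $\mathbf i$ is the prefix belonging to $\mathcal I_n$. The integrand is bounded, which gives the upper bound in (8).

For the lower bound, take the minimizing $s$. By (6), we have $m_w=L/\lambda(s)+O(\sqrt L)$ on a set of $\mu_s$-measure at least $1/2$. Consider the two factors of the integrand on that set.

- The first equals $1$ if $s=1$. If $s>1$, minimality gives $n\ge L/\lambda(s)$, so $|\mathbf i|\le we^{O(\sqrt L)}$.
- The second equals $1$ if $s=s_q$. If $s<s_q$, minimality gives $n\le L/\lambda(s)$, so $n-m\lesssim\sqrt L$.

The integral is therefore at least $e^{-O(\sqrt L)}$. This proves (c), without using $\gamma<\gamma_{\rm w}$.

Now let $n$ be a large multiple of $L$. Then $\mathcal I_n=\mathcal I$, and the error in (7) is negligible. Equation (22) with $s=s_q$ gives $C_\infty^q\int_D\varphi^q\asymp w^{1-s_q}$. The case $q=1$ yields $C_\infty\asymp1$, completing (a), and (b) follows. In the same way, (21) gives

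$$\int_{\hat R_{\mathbf i}}\varphi\gtrsim|\mathbf i|\,r^{-m},\qquad\mathbf i\in\mathcal I.\tag{23}$$

### D. Onset times

Take $s=s_q$ and $n=O(L)$, since later times are covered by (7). By (5), for $\mathbf i\in\mathcal I$,

$$|\mathbf i|\,r^{-qm}\asymp w^{1-s}\mu_s(\mathbf i).\tag{24}$$

Letting $k\to\infty$ in (16) identifies the eigenmode term of (11) as $\sum_{\mathcal I}\rho^{k-m}\psi(F_0)\pi_{\mathbf i}(h)$. Subtract it from $\sum_{\mathcal I_k}\mathcal C_{\mathbf i}(k)$. Use (16) for the words of $\mathcal I$ with $m\le k$, and bound all other terms separately. The difference is at most a constant times

$$\sum_{\mathbf i\in\mathcal I}r^{k-m}\theta^{(k-m)_+}H_{\mathbf i}+\sum_{\text{depth }k,\ |\mathbf j|>w}H_{\mathbf j}.$$

Apply (20) to each sum. For the first, use (24). For the second, use

$$\sum|\mathbf j|\le w^{1-s}\sum|\mathbf j|^s\asymp w^{1-s}r^{qk}\mu_s(m_w>k).$$

Dividing by the norm given in (b), we find

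$$E_q(n)^q\lesssim\int\theta^{q(k-m_w)_+}\,d\mu_s+\kappa^q.$$

Equation (6) now gives the second statement of (d).

For the first statement, recall that $C\le1$. If $\mathbf i\in\mathcal I$ has $m>n+k_2$, with $k_2$ a large constant, then (23) gives

$$\int_{\hat R_{\mathbf i}}\bigl(C_\infty r_\kappa^n\varphi-C\bigr)\gtrsim|\mathbf i|\,r^{n-m}.$$

Jensen's inequality and (24) yield $E_q(n)^q\gtrsim\mu_s(m_w>n+k_2)$. By (6), this measure is at least $1/2$ for $n\le t_q-u_0\sqrt L$. Theorem 1 is proved. ∎

## VII. Deviations caused by the walls

In Ref. [1], the free trajectories along the walls were taken to shield the butterfly saddle. This is correct on logarithmic times, since (8) holds whatever the value of $\gamma_{\rm w}$. At later times it can fail, and the threshold in Theorem 1 is sharp.

**Theorem 2.** *Assume (A1) and (A2). As $\kappa\to0$, the lower and upper limits in $n$ of $-n^{-1}\log\int_DC(z,n)\,dz$ both tend to $\min(\gamma,\gamma_{\rm w})$.*

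Our last result covers breaststroke flows and needs no hyperbolicity. It is an open-flow counterpart of the late exponential regime described for closed vessels [7].

**Theorem 3.** *Drop (A1) and (A2). Assume no-slip walls with $U'(0)>0>U'(1)$, and suppose that the period-averaged shear rate vanishes at some point of a wall. For each small $\kappa$, the propagator has a positive eigenfunction $\varphi$, with eigenvalue $r_\kappa$, such that $r_\kappa^{-n}C(\cdot,n)$ converges to a positive multiple of $\varphi$. This holds for every bounded, compactly supported, nonzero $f_0\ge0$, exponentially fast and uniformly on bounded sets. Moreover, $r_\kappa\to1$ as $\kappa\to0$.*

Both proofs magnify a point of a no-slip wall, with shear rate $\hat g(t)$, by the factor $1/w$. On bounded time intervals, the backward path converges as $\kappa\to0$ to a process $(\xi,\eta)$. Here $\eta\ge0$ is a reflected Brownian motion with generator $\partial_\eta^2$, and

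$$d\xi=-\hat g(-t)\eta\,dt+\sqrt2\,d\mathbf B_1.$$

Start in the box $\mathcal B=[-1,1]\times[0,1]$, and put $I=\int_0^N\hat g(-t)\eta\,dt$. Given $\eta$, the variable $\xi_N$ is Gaussian. The probability of being inside $\mathcal B$ at time $N$ is thus at least

$$cN^{-1/2}\,\mathbb E\bigl[e^{-(|I|+2)^2/4N};\ \eta_N<1\bigr].\tag{25}$$

Suppose that for one integer $N$ this exceeds $e^{-\gamma_1N}$, uniformly over $\mathcal B$. The same then holds for the true return probability at small $\kappa$. Iterate this bound, and use the strict positivity of the kernel of $P$ to connect the box with the blob and the observation window. We get $C(\cdot,n)\ge c(\kappa)e^{-\gamma_1n}$ on bounded sets for large $n$.

*Proof of Theorem 2.* The case $\gamma<\gamma_{\rm w}$ follows from Theorem 1. Let $\gamma\ge\gamma_{\rm w}$. For any $\gamma'<\gamma_{\rm w}$, Eqs. (10) and (17) give $\|P^N\|\lesssim w^{-3}e^{-\gamma'N}$. Taking $N$ to be a large multiple of $L$ shows that the decay rate is at least $\gamma_{\rm w}-o(1)$.

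For the converse, magnify a point with $x>\ell$ where $\hat g=g$. Take $\beta$ and $\Psi$ as in Lemma 1, now with $g'=g$, so that $\gamma_{\rm w}=2\beta^2$. Change measure by the martingale

$$e^{3\beta^2N-\beta I}\,\Psi(\eta_N)/\Psi(\eta_0).$$

Under the new measure, $\eta$ is ergodic with invariant density proportional to $\Psi^2$. Its mean is the derivative of the lowest Neumann eigenvalue $c_0b^{2/3}$ of $-\partial_\eta^2+b\eta$ at $b=\beta g$, namely $2\beta/g$.

The event $\{|I/N-2\beta|<\epsilon,\ \eta_N<1\}$ therefore has probability bounded below for large $N$, uniformly over $\mathcal B$. Restricting (25) to this event gives the lower bound

$$\exp N\bigl(-3\beta^2+2\beta^2-\beta^2-O(\epsilon)\bigr)=e^{-N(\gamma_{\rm w}+O(\epsilon))}.$$

Since $\epsilon$ is arbitrary, the decay rate is at most $\gamma_{\rm w}+o(1)$. ∎

*Proof of Theorem 3.* Repeat Lemma 1 with the core replaced by the whole region $|x|\le\ell$. We get $\gamma'>0$ and a bounded set $K'$, reaching the walls, outside which $PW\le e^{-\gamma'}W$. On functions bounded by a multiple of $W$, the operator $1_{K'}P$ is compact by parabolic regularity. The essential spectral radius of $P$ is thus at most $e^{-\gamma'}$.

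Magnify the point where $\hat g$ has mean zero. Its primitive is bounded, so integration by parts shows that $I/\sqrt N$ has uniformly Gaussian tails. Hence $|I|>N^{3/4}$ has probability $O(e^{-c\sqrt N})$, whereas $\eta_N<1$ has probability $\gtrsim N^{-1/2}$. The bound (25) is therefore $e^{-o(N)}$. So the spectral radius $r_\kappa$ is at least $1-o(1)$, and exceeds the essential one.

A positive operator with this property has a nonnegative eigenfunction $\varphi$ and a nonnegative eigenfunctional $\psi$ at its spectral radius [19]. We have $\psi(1_{K'})>0$, since otherwise $r_\kappa\psi(W)\le e^{-\gamma'}\psi(W)$. As the kernel of $P$ is strictly positive, so are $\psi$ and $\varphi$.

If $f$ is an eigenfunction whose eigenvalue has modulus $r_\kappa$, then $P|f|\ge r_\kappa|f|$. Applying $\psi$ forces equality, so $f$ has constant phase. Hence $r_\kappa$ is the only eigenvalue of this modulus, and its eigenspace is one-dimensional. There is no Jordan block because $\psi(\varphi)>0$. The convergence follows, and $r_\kappa\le1$ because $C$ is bounded. ∎

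## VIII. Conclusions

For an open flow with a hyperbolic saddle, the strange eigenmode is a property of the advection-diffusion equation itself, with a gap independent of the diffusivity. The pressure of the saddle determines the decay rate, the moments of the pattern and the whole approach to it. Each moment joins the eigenmode at its own time $t_q$, so a collapse of the low moments does not imply that the high ones have converged.

No-slip walls set a second rate, $0.3958\,g$, and the slower of the two rates prevails. With a separation point, an eigenmode still exists but decays arbitrarily slowly as $\kappa\to0$. This is compatible with its absence over the few tens of periods recorded in Ref. [1].

We have assumed a smooth velocity field and, in Theorems 1 and 2, uniform hyperbolicity. Solid rods are not modelled, and we have not verified (A2) for the eggbeater device. The time at which the walls take over in Theorem 2, and the precise decay rate in Theorem 3, remain to be determined.
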